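\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Log}{{\rm Log}}
\newcommand{\pist}{\pi_1^{\rm st}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[The integral Hodge conjecture and mirror symmetry]
{The Integral Hodge Conjecture and Mirror Symmetry for Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a desingularization of a very general Calabi-Yau hypersurface
defined by a $5$-dimensional reflexive polytope, and let $X^*$ be its mirror.
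We prove that $X$ satisfies the integral Hodge conjecture in codimension $2$
if and only if the stringy fundamental group of $X^*$ is trivial. The
non-algebraic classes that we construct are differences of Lagrangian spheres.
In dimension $3$ the same differences form the Brauer group. As an
application we find, in every even dimension $\geq 4$, a smooth simply
connected Calabi-Yau manifold whose very general deformation violates the
integral Hodge conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

For a smooth complex projective variety $X$ consider the groups
\[ B(X):={\rm Tors}(H^3(X,\Z)),\qquad
Z^4(X):=\frac{\{\mbox{Hodge classes in }H^4(X,\Z)\}}
{\{\mbox{algebraic classes}\}}. \]
Both are birational invariants (for the second, see \cite{SV}). The first is
the Brauer group of $X$ if $h^{2,0}(X)=0$. The second vanishes exactly when
the integral Hodge conjecture holds for cycles of codimension $2$ on $X$.

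Let $\Delta\subset M_\R$ be a reflexive polytope of dimension $d\geq4$. The
hypersurfaces with Newton polytopes $\Delta$ and $\Delta^*$ form a mirror pair
of Calabi-Yau varieties of dimension $d-1$ \cite{B}. We denote by $X$ a
desingularization of the first one, and by $X^*$ the second one. Let
$M'\subset M$ be the sublattice generated by $\Delta\cap M$. Following Batyrev
and Kreuzer \cite[Remarks 1.10, 1.11]{BK}, we call
\[ \pist(X^*):=M/M' \]
the \emph{stringy fundamental group} of $X^*$. It is the usual fundamental
group of a toric crepant resolution of $X^*$ whenever there is one.

For $d=4$, Batyrev and Kreuzer went through the classification of reflexive
polytopes by computer and found that
\begin{equation}\label{bk}
B(X)\cong\Hom(\pist(X^*),\Q/\Z).
\end{equation}
They asked for the reason behind this isomorphism. We give one which works in
all dimensions, and we show that for $4$-folds it decides a question about
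algebraic cycles. Our main result (Theorem \ref{main}) says that for every
$5$-dimensional reflexive polytope and very general $X$ one has
\begin{equation}\label{iff}
Z^4(X)=0\quad\Longleftrightarrow\quad\pist(X^*)=0 .
\end{equation}
Moreover, $Z^4(X)$ always has a subgroup which maps onto
$\Hom(\pist(X^*),\Q/\Z)$. No classification of polytopes is used.

The statements \eqref{bk} and \eqref{iff} have a common source. The finite
group $G:=\Hom(M/M',\C^*)$ acts on $X$ by torus translations. For suitable real
coefficients, the positive real points of $X$ form a Lagrangian sphere $S$. We
study the classes
\[ [gS]-[S]\in H^{d-1}(X,\Z),\qquad g\in G. \]
They have no Hodge components of type $(p,q)$ with $\min(p,q)\leq1$. So they
are torsion classes for $d=4$ and Hodge classes for $d=5$. On the other hand, if
$g\neq1$ and $X$ is very general, then $[gS]-[S]$ is not supported on any
algebraic subset of codimension $2$ (Theorem \ref{rho}). The sphere $S$ is
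expected to be mirror to the structure sheaf (see \cite{AGIS}). One may
therefore think of $gS$ as the mirror of a torsion line bundle, and of our
obstruction as the mirror of the determinant.

Voisin proved the integral Hodge conjecture for Calabi-Yau $3$-folds \cite{V1}.
It fails for some $3$-folds of Kodaira dimension zero, by Benoist and Ottem
\cite{BO}, and for very general principally polarized abelian varieties of
dimension $\geq4$, by Engel, de Gaay Fortman and Schreieder \cite{EGS}. For
toric hypersurfaces there are results of Bruzzo and Grassi on rational Hodge
classes \cite{BrG}, and of Skauli on integral curve classes \cite{Sk}. We obtain
counterexamples with holonomy $SU(2r)$, for every $r\geq2$, which persist under
very general deformation (Theorem \ref{ex}). The $4$-dimensional one is a smooth
Calabi-Yau compactification of
\[ a_0+\sum_{i=1}^5a_i(x_i+x_i^{-1})=0,\qquad y^2=x_1x_2x_3x_4 . \]

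The idea of testing Hodge classes in a maximal degeneration is due to Kontsevich
(see \cite{Zh}), and degenerations of this kind are also central in \cite{EGS}.
Our torus bundle in Section 2 lies over a graph in the integral affine sphere of
Haase and Zharkov \cite{HZ}. Differences of sections of torus fibrations were
studied by Gross \cite{Gr}, and cycles over graphs by Ruddat and Siebert
\cite{RS}. Sections 3 and 4 are guided by the relation between $Z^4(X)$ and
unramified cohomology found by Colliot-Th\'el\`ene and Voisin \cite{CTV}.

We do not determine the whole group $Z^4(X)$ when it is non-zero (see Remark
\ref{open}).

\section{Symmetries of toric hypersurfaces}

Let $M$ and $N$ be dual lattices of rank $d\geq4$. The torus
$\T:=\Hom(M,\C^*)$ is the product of its maximal compact subgroup $K$ and its
positive part $\T_+$, and $H^*(\T,\Z)=\Lambda^*M$. We fix a reflexive polytope
$\Delta\subset M_\R$ with dual
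\[ \Delta^*=\{u\in N_\R:\ \langle m,u\rangle\geq-1\ \ \forall m\in\Delta\}. \]
We also fix a smooth projective toric variety $\PP$ whose fan $\Sigma$
subdivides the normal fan of $\Delta$. A cone $\sigma\in\Sigma$ determines an
orbit closure $\PP_\sigma$, the lattice $M_\sigma:=M\cap\sigma^\perp$, and the
face $\theta_\sigma\subset\Delta$ on which all elements of $\sigma$ attain their
minimum. We identify a ray of $\Sigma$ with its primitive generator $v$, and the
corresponding orbit with the torus $\T_v:=\Hom(M_v,\C^*)$.

The Laurent polynomials $f=\sum_{m\in\Delta\cap M}c_mx^m$ are the sections of a
globally generated $\T$-linearized line bundle $L$ on $\PP$. We call $f$
\emph{nondegenerate} if its zero scheme $X=X_f\subset\PP$ is transversal to all
orbits. In this case we put
\[ W:=X\cap\T,\qquad X_\sigma:=X\cap\PP_\sigma,\qquad Y_v:=X\cap\T_v . \]
The divisor $D:=X\setminus W$ has simple normal crossings. Nondegenerate
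polynomials, taken up to a scalar, form a Zariski open subset $U$ of a
projective space. Over $U$ the varieties $X_f$ and their strata form
topologically locally trivial families. ``Very general'' means outside a
countable union of proper subvarieties of $U$.

We need two known results.

\begin{theorem}[Oka \cite{Oka}; see {\cite[\S1]{BK}}]\label{oka}
For a nondegenerate hypersurface $W\subset\T$ with Newton polytope of dimension
$d=\dim\T$, the map $H_i(W,\Z)\to H_i(\T,\Z)$ is bijective for $i<d-1$ and
surjective for $i=d-1$.
\end{theorem}

In particular $H^i(W,\Z)=\Lambda^iM$ for $i<d-1$, and $H^{d-1}(W,\Z)$ has no
torsion.

\begin{theorem}[Haase--Nill \cite{HN}]\label{hn}
The lattice $M'$ generated by $\Delta\cap M$ is already generated by the lattice
points in the faces of codimension $2$ of $\Delta$.
\end{theorem}

The group $G=\Hom(M/M',\C^*)\subset K$ fixes every section of $L$. Hence it acts
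on every $X_f$, and its action on cohomology commutes with parallel transport.
We define
\[ I(X)\subset H^{d-1}(X,\Z) \]
to be the subgroup generated by all classes $gh-h$ with $g\in G$ and
$h\in H^{d-1}(X,\Z)$.

\begin{theorem}\label{types}
Let $k\geq1$ and assume that $k\Delta\cap M\subset M'$. Then $G$ acts trivially
on $H^{p,q}(X)$ whenever $\min(p,q)\leq k$.
\end{theorem}

\begin{proof}
By Hodge symmetry it is enough to treat $H^*(X,\Omega^p_X)$ for $p\leq k$. Write
$\Omega^a_\sigma$ for the sheaf of $a$-forms on $X_\sigma$ with logarithmic poles
along the smaller strata. Residues give an exact sequence
\[ 0\to\Omega_X^p\to\Omega^p_0\to\bigoplus_{\dim\sigma=1}\Omega^{p-1}_\sigma
\to\bigoplus_{\dim\sigma=2}\Omega^{p-2}_\sigma\to\cdots \]
By transversality we have an exact sequence of vector bundles
\[ 0\to L^{-1}|_{X_\sigma}\to M_\sigma\otimes\kO_{X_\sigma}\to
\Omega^1_\sigma\to0 . \]
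So $\Omega^a_\sigma$ has a Koszul resolution by the sheaves
$\Lambda^{a-i}M_\sigma\otimes L^{-i}|_{X_\sigma}$, $0\leq i\leq a$. Finally,
$L^{-i}|_{X_\sigma}$ is resolved by $L^{-i-1}|_{\PP_\sigma}$ and
$L^{-i}|_{\PP_\sigma}$. All these sequences are $G$-equivariant, with the trivial
action on $M_\sigma$.

It remains to show that $G$ acts trivially on $H^*(\PP_\sigma,L^{-i})$, where
$0\leq i\leq k$ if $\sigma\neq0$ and $0\leq i\leq k+1$ if $\sigma=0$. This is
clear for $i=0$. For $i>0$ the weights of $\T$ on this space are the negatives
of the lattice points in the relative interior of $i\theta_\sigma$
\cite[Theorem 9.2.7]{CLS}. These points lie in $k\Delta$. Indeed, this is obvious
for $i\leq k$, and the interior lattice points of $(k+1)\Delta$ lie in $k\Delta$
by reflexivity. So all weights belong to $M'$.
\end{proof}

The assumption always holds for $k=1$. This gives:

\begin{coro}\label{hodge}
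If $d=4$, then $I(X)\subset B(X)$. If $d=5$, then $I(X)$ consists of Hodge
classes.
\end{coro}

\section{Classes supported in codimension 2}

We denote by $N^2H^i(X,\Z)$ the group of classes which vanish on the complement
of some closed algebraic subset of codimension $\geq2$. It contains the classes
of all algebraic cycles of codimension $\geq2$. The following standard argument
allows us to move such supports in a family.

\begin{lemma}\label{spread}
Let $\mathcal Y\to U$ be a topologically locally trivial family of
equidimensional quasi-projective varieties $Y_f$, and let $f_0\in U$ be very
general. Let $Z\subset Y_{f_0}$ be closed of codimension $\geq c$. Then there are
a dense Zariski open subset $U'\subset U$ and an algebraic family of closed
subsets $Z_f\subset Y_f$ $(f\in U')$ of codimension $\geq c$ with the following
property. If a cohomology class on $Y_{f_0}$, with any constant coefficients,
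vanishes on $Y_{f_0}\setminus Z$, then each of its parallel transports to a point
$f\in U'$ vanishes on $Y_f\setminus Z_f$.
\end{lemma}

\begin{proof}
Use the relative Hilbert scheme of a compactification of $\mathcal Y$ and
generic topological triviality \cite{Ve}. They show that the pairs $(f,Z)$ are
parametrized by countably many irreducible varieties $H$, over each of which the
pair $(Y_f,Z)$ is topologically locally trivial. Let $f_0$ lie outside the images
of those $H$ which do not dominate $U$. Then $(f_0,Z)$ belongs to some $H$
dominating $U$.

Choose a subvariety $H'\subset H$ which is dominant and generically finite over
$U$. Let $Z_f$ be the union of the subsets given by the points of $H'$ over $f$.
Over a suitable $U'$ the map $H'\to U$ is finite and surjective, and the pair
$(Y_f,Z_f)$ is locally trivial. There the kernels of
$H^*(Y_f)\to H^*(Y_f\setminus Z_f)$ form a local subsystem. It extends to a local
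subsystem over $U$, because $\pi_1(U')\to\pi_1(U)$ is onto. Transport along a
path in $H$ from $(f_0,Z)$ to a point of $H'$ over $U'$ shows that our class lies
in this subsystem.
\end{proof}

Let $F=\sum c_mx^m$ be a sum over the non-zero lattice points of $\Delta$, with
general coefficients $c_m>0$. For small $t>0$ the polynomial
\[ f_t:=1-tF \]
is nondegenerate. In logarithmic coordinates $F$ is a proper strictly convex
function on $\T_+$. Therefore
\[ S:=X_{f_t}\cap\T_+ \]
is a sphere of dimension $d-1$. The next theorem holds in every dimension.

\begin{theorem}\label{rho}
For very general $f$ there is a surjective homomorphism
\[ \rho:\ I(X)\to G \]
which vanishes on $I(X)\cap N^2H^{d-1}(X,\Z)$. One has $\rho(gs-s)=g$ for all
$g\in G$, where $s$ is a parallel transport of the Poincar\'e dual class of a
sphere $S$ as above.
\end{theorem}

\begin{proof}
The group $N^2H^{d-1}(X,\Z)$ is finitely generated, so it is supported on a
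single closed subset $Z$ of codimension $\geq2$. Apply Lemma \ref{spread} to $Z$.
Choose $F$ with positive coefficients such that $f_t\in U'$ for all but finitely
many $t$. Write $X_t$ and $Z_t$ for the corresponding fibres. We shall construct,
for small $t>0$, a torus bundle $E$ and a $G$-equivariant map
\[ \phi:\ E\to X_t\setminus Z_t, \]
and obtain $\rho$ from $\phi^*$.

In this proof $m$ denotes a vertex of $\Delta$, and $Q_m\subset\Delta^*$ the dual
facet. We denote by $v$ a vertex of $\Delta^*$, and by $u\mapsto\bar u$ the
projection $N_\R\to N_\R/\R v$. We write $m\sim v$ if $\langle m,v\rangle=-1$,
that is, if $v\in Q_m$. Define $\Log_t:\T\to N_\R$ by
\[ |x^\mu|=t^{\langle\mu,\Log_tx\rangle}\qquad(\mu\in M), \]
and in the same way $\Log_t:\T_v\to N_\R/\R v$. The quotient map $\T\to\T_v$
extends to a fibration in affine lines
\[ \pi_v:\ \T\cup\T_v\to\T_v . \]

\medskip\noindent
\emph{Step 1: a graph which avoids the support.}
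Consider the closure of $\pi_v(Z_t\cap(\T\cup\T_v))$ as a subvariety of $\T_v$
over the field $\C(t)$. It has dimension $\leq d-3$. By the theorem of Bieri and
Groves \cite{BiG}, its tropicalization $R_v\subset N_\R/\R v$ is a finite
polyhedral complex of dimension $\leq d-3$, hence of codimension $\geq2$. Near a
point outside $R_v$, one of the equations of this subvariety has a single
dominant term as $t\to0$. Therefore a compact set disjoint from $R_v$ is disjoint
from $\Log_t\pi_v(Z_t\cap(\T\cup\T_v))$ for all small $t$.

If $m\sim v$, the projection maps the affine span of $Q_m$ bijectively onto
$N_\R/\R v$. So we can choose a point $u_m$ in the relative interior of $Q_m$
with $\bar u_m\notin R_v$ for all $v\sim m$. The points $\bar u_m$ are interior to
the projection of $\Delta^*$. Let $b_v$ be a general interior point of this
projection. Since $R_v$ has codimension $\geq2$, the segments
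$[b_v,\bar u_m]$, $m\sim v$, do not meet $R_v$.

\medskip\noindent
\emph{Step 2: the tori attached to $m$.}
The vector $m$ is primitive, so $K_m:=\{k\in K:k^m=1\}$ is a connected torus of
dimension $d-1$. It contains $G$. Fix $a_m\in\T_+$ with $c_ma_m^m=1$, and put
$p_m:=t^{u_m}a_m\in\T_+$. We have $1+\langle\mu,u_m\rangle>0$ for every lattice
point $\mu\neq m$ of $\Delta$. Hence
\[ f_t\bigl(p_m\,k\exp(\lambda\xi)\bigr)=1-e^{-\lambda}+o(1)\qquad(t\to0) \]
uniformly for $k\in K_m$, $\xi\in Q_m$ and $\lambda\in\C$, $|\lambda|\leq1$. Here
$\exp:N_\C\to\T$ is given by $\exp(\eta)^\mu=e^{\langle\mu,\eta\rangle}$.

By Rouch\'e's theorem this function has exactly one zero $\lambda(k,\xi)$ in the
unit disc. We obtain a continuous $G$-equivariant map
\[ \phi_m:\ K_m\times Q_m\to X_t,\qquad
(k,\xi)\mapsto p_m\,k\exp(\lambda(k,\xi)\xi). \]
The map $\Log_t\circ\phi_m$ tends uniformly to $u_m$. So the image of $\phi_m$
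misses $Z_t$ for small $t$.

\medskip\noindent
\emph{Step 3: the tori attached to $v$.}
Put $C:=(1-\varepsilon)\Delta^*$ for a small $\varepsilon>0$. For small $t$ we
have $|tF|<1$ on $\Log_t^{-1}(C)$. Let $x\in\Log_t^{-1}(C)$. The fibre of $\pi_v$
through $x$ is parametrized by $z\mapsto z^vx$, $z\in\C$. On this fibre $X_t$ is
given by the polynomial $zf_t(z^vx)$. By Rouch\'e's theorem it has exactly one
zero with $|z|<1$, and this zero is simple.

Since $C$ is convex and $f_t$ has no zeros over $C$, the resulting point of $X_t$
depends only on $\pi_v(x)$. Thus $\pi_v$ has a continuous $G$-equivariant section
\[ \sigma_v:\ \Log_t^{-1}(\overline C)\to X_t, \]
where $\overline C$ is the projection of $C$. It is a holomorphic open embedding
over the interior of $\overline C$. We take $\varepsilon$ so small that this
interior contains all segments $[b_v,\bar u_m]$.

Let $\Gamma_v$ be a tree with one central vertex and one leg for each $m\sim v$.
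Map it to the positive part of $\T_v$ by a map $\gamma_v$ such that
$\Log_t\circ\gamma_v$ sends the leg $m$ linearly to the segment from $b_v$ to
$\Log_t\pi_v(p_m)$. These segments converge to $[b_v,\bar u_m]$. Let $K_v$ be the
maximal compact subgroup of $\T_v$. By Step 1, for small $t$ we get a map
\[ \phi_v:\ K_v\times\Gamma_v\to X_t\setminus Z_t,\qquad
(k,y)\mapsto\sigma_v(k\,\gamma_v(y)). \]

\medskip\noindent
\emph{Step 4: gluing.}
If $m\sim v$, then $\pi_v:K_m\to K_v$ is an isomorphism, and we claim that
\begin{equation}\label{glue}
\phi_m(k,v)=\sigma_v(\pi_v(p_mk)).
\end{equation}
The line $u_m+\R v$ meets the interior of $C$. It does so at a point
$u_m-\tau v$ with $\tau>0$, because $\langle m,u_m-\tau v\rangle=\tau-1$. So
$\phi_m(k,v)=z^vx$ with $z=t^\tau<1$ and $\Log_tx\in C$. Now \eqref{glue} follows
from the uniqueness in Step 3.

Form a space $\Gamma$ from the disjoint union of all $Q_m$ and all $\Gamma_v$ by
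identifying the end of the leg $m$ of $\Gamma_v$ with the point $v\in Q_m$. It is
homotopy equivalent to a connected graph. The isomorphisms $K_m\to K_v$ glue the
products $K_m\times Q_m$ and $K_v\times\Gamma_v$ into a bundle $E\to\Gamma$ of
compact tori. The group $G$ acts on $E$ by translations in the fibres. By
\eqref{glue}, the maps $\phi_m$ and $\phi_v$ define the required map $\phi$.

The sphere $S$ meets the fibre $\phi_m(K_m\times\{v\})$ in exactly one point.
Indeed, suppose that $p_mk\exp(\lambda v)$ is positive with $|\lambda|<1$.
Evaluating the character $m$ shows that $\lambda$ is real, and hence $k=1$.
Conversely, $\lambda(1,v)$ is real by uniqueness. In the chart $\sigma_v$, near
this point, $S$ is the positive part of $\T_v$ and the fibre is a $K_v$-orbit. So
the intersection is transversal. Thus the class $s$ dual to a suitably oriented
$S$ has degree $1$ on the fibres of $E$. In particular, the fibres can be
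oriented compatibly.

\medskip\noindent
\emph{Step 5: the action of $G$ on $H^{d-1}(E,\Z)$.}
Let $\Lambda$ be the local system on $\Gamma$ formed by the first homology groups
of the fibres. By Poincar\'e duality it is also the local system of their groups
$H^{d-2}$. The Mayer--Vietoris sequence gives
\[ 0\to H^1(\Gamma,\Lambda)\to H^{d-1}(E,\Z)
\stackrel{\deg}{\longrightarrow}\Z\to0 . \]
Translations act trivially on the cohomology of a torus, so $G$ acts trivially on
the two outer terms. An element $g\in G$ is a section of the local system
$\Lambda_\R/\Lambda$. We consider its image under the connecting homomorphism
\[ \delta:\ H^0(\Gamma,\Lambda_\R/\Lambda)\to H^1(\Gamma,\Lambda). \]

Let $e\in H^{d-1}(E,\Z)$ be the Thom class of the zero section. It has degree
$1$. Over each contractible piece $Q_m$ or $\Gamma_v$, lift $g$ to a vector $w_m$
or $w_v$ of $\Lambda_\R$. Over this piece, the path from $0$ to $g$ along the
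lift is dual to a cochain with coboundary $ge-e$. On the fibre where $Q_m$ meets
$\Gamma_v$, the two paths differ by the loop $w_m-w_v\in\Lambda$. These loops
form the \v{C}ech cocycle of $\delta(g)$. Hence $ge-e=\delta(g)$, after fixing
the sign of $\delta$. It follows that
\begin{equation}\label{action}
gh-h=\deg(h)\,\delta(g)\qquad\mbox{for all }h\in H^{d-1}(E,\Z).
\end{equation}

Next we show that $H^0(\Gamma,\Lambda_\R)=0$. A section is a collection of
vectors $w_m\in m^\perp\subset N_\R$ such that $w_m-w_{m'}\in\R v$ whenever
$m\sim v$ and $m'\sim v$. An edge $[m,m']$ of $\Delta$ lies in two facets with
linearly independent normals. So $w_m=w_{m'}$ for every edge, and all the $w_m$
are equal. This common vector is orthogonal to all vertices of $\Delta$, hence
zero. Therefore $\delta$ is injective.

By \eqref{action}, $\phi^*$ maps $I(X_t)$ to $\delta(G)\cong G$. We put
$\rho:=\delta^{-1}\circ\phi^*$. By Step 4 we have $\rho(gs-s)=g$. Since $\phi$
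misses $Z_t$, the map $\rho$ kills every class of $I(X_t)$ which vanishes on
$X_t\setminus Z_t$. By Lemma \ref{spread}, parallel transport to $X$ completes
the proof.
\end{proof}

\section{Unramified classes on toric hypersurfaces}

Let $\cA$ be an abelian group. The residue along $Y_v$ of a class
\[ \alpha\in H^{d-2}(W,\cA)=\Lambda^{d-2}M\otimes\cA \]
is, up to sign, the restriction to $Y_v$ of the contraction
\[ \iota_v\alpha\in\Lambda^{d-3}M_v\otimes\cA=H^{d-3}(\T_v,\cA). \]
We say that $\alpha$ is \emph{unramified} if, for every ray $v$ of $\Sigma$, this
residue vanishes on a dense Zariski open subset of $Y_v$.

\begin{lemma}\label{test}
Let $f$ be very general. If $\gamma\in\Lambda^jM_v\otimes\cA$ vanishes on a dense
Zariski open subset of $Y_v$, then
\[ (m-m')\wedge\gamma=0\qquad\mbox{for all }m,m'\in\theta_v\cap M. \]
\end{lemma}

\begin{proof}
Let $m\neq m'$. Apply Lemma \ref{spread} with $c=1$ to the family of the
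varieties $Y_v$. Choose $F\in H^0(\PP,L)$ such that $x^m-x^{m'}+tF$ lies in $U'$
for all but finitely many $t$, and let $F_v$ be the part of $F$ supported on
$\theta_v$. Consider the hypersurfaces
\[ Y_t=\{x^{m-m'}-1+t\,x^{-m'}F_v=0\}\subset\T_v . \]
For small $t\neq0$ the class $\gamma$ vanishes on $Y_t\setminus Z_t$, where the
$Z_t$ form an algebraic family of subsets of dimension $\leq d-3$. Their limit
$Z_0\subset Y_0$ also has dimension $\leq d-3$.

The fibre $Y_0$ is smooth and reduced. Its component through $1$ is a subtorus
$\T'$ of dimension $d-2$ with character lattice $M_v/\Z e$, where $e$ is the
primitive vector in the direction of $m-m'$. Take a non-zero Laurent polynomial
on $\T'$ which vanishes on $Z_0\cap\T'$. One of its terms dominates the sum of
the others on some translate of the maximal compact subgroup of $\T'$. This
compact torus misses $Z_0$, so it deforms into $Y_t\setminus Z_t$ for small $t$.
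Therefore $\gamma$ maps to zero in $\Lambda^j(M_v/\Z e)\otimes\cA$. This means
that $e\wedge\gamma=0$.
\end{proof}

We fix an orientation of $M$. It identifies $\Lambda^{d-1}M\otimes\cA$ with
$\Hom(M,\cA)$.

\begin{theorem}\label{unram}
Let $f$ be very general, and let $\alpha\in\Lambda^{d-2}M\otimes\cA$ be
unramified. Then
\[ w(\alpha):=m\wedge\alpha\in\Hom(M,\cA) \]
is the same for all lattice points $m$ in faces of codimension $2$ of $\Delta$,
and it vanishes on $M'$. If $M'=M$, then $\alpha=0$.
\end{theorem}

\begin{proof}
Let $m,m'$ be lattice points in a face $\theta$ of codimension $2$. Since
$\Sigma$ is smooth, the normal cone of $\theta$ contains two rays $v_1,v_2$ of
$\Sigma$ which are part of a basis of $N$. We have $\theta\subset\theta_{v_i}$
and $\langle m-m',v_i\rangle=0$. By Lemma \ref{test},
\[ \iota_{v_i}\bigl((m-m')\wedge\alpha\bigr)
=-(m-m')\wedge\iota_{v_i}\alpha=0\qquad(i=1,2). \]
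An element of $\Lambda^{d-1}M\otimes\cA$ killed by both contractions is zero. So
$m\wedge\alpha=m'\wedge\alpha$. The union of the faces of codimension $2$ is
connected, and this proves the first claim.

For all these lattice points $m$ we have
$m\wedge w(\alpha)=m\wedge m\wedge\alpha=0$. They generate $M'$ by Theorem
\ref{hn}, so $w(\alpha)$ vanishes on $M'$. If $M'=M$, then $w(\alpha)=0$. Hence
$m\wedge\alpha=0$ for a set of generators of $M$, which forces $\alpha=0$.
\end{proof}

For $3$-folds we recover the isomorphism \eqref{bk} of Batyrev and Kreuzer,
together with explicit representatives of the torsion classes.

\begin{coro}
If $d=4$, then $B(X)=I(X)$, and the map $g\mapsto gs-s$ is an isomorphism
$G\cong B(X)$.
\end{coro}

\begin{proof}
The statement is topological, so we may take $f$ very general. By
\cite[Theorems 3.3--3.5]{BK}, $B(X)$ embeds in $\Lambda^2M\otimes\Q/\Z$, and its
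elements $\alpha$ have zero residues on all $Y_v$. Let $v$ be a vertex of
$\Delta^*$. By Theorem \ref{oka} applied to $Y_v$, we have $\iota_v\alpha=0$.
Taking for $m$ a vertex of $\theta_v$, we get $\iota_vw(\alpha)=-\alpha$. So $w$
embeds $B(X)$ in $\Hom(M/M',\Q/\Z)$, and $|B(X)|\leq|G|$. On the other hand,
$I(X)\subset B(X)$ by Corollary \ref{hodge}, and $\rho$ maps $I(X)$ onto $G$.
\end{proof}

\section{The integral Hodge conjecture for Calabi-Yau 4-folds}

In this section $d=5$. We first prove a theorem of Noether--Lefschetz type by the
classical monodromy argument (cf.\ \cite[Chapter 3]{V2}).

\begin{theorem}\label{nl}
Assume that $M'=M$ and that $f$ is very general. Then every Hodge class in
$H^4(X,\Z)$ restricts to zero in $H^4(W,\Z)$.
\end{theorem}

\begin{proof}
Since $H^4(W,\Z)$ has no torsion, we may work with rational coefficients. For
very general $f$ the Hodge classes of $X$ form the stalk of a local subsystem
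$\mathcal H$ over $U$, all of whose stalks consist of Hodge classes (see
\cite{CDK} for the algebraicity of the exceptional loci).

Let $U_1\supset U$ be the open set of those $f$ for which $X_f$ is transversal to
all orbits except possibly $\T$. For $f\in U_1$ the singular locus of $X_f$ is a
complete subvariety of $\T$, hence finite. Since $M'=M$, the monomials in
$\Delta$ embed $\T$ in a projective space. Its conormal variety is irreducible,
and it is quasi-finite over $U_1$. So $U_1\setminus U$, if not empty, is an
irreducible hypersurface, open in the dual variety. By the biduality theorem
\cite[Chapter 1]{GKZ}, its general point corresponds to a hypersurface $X_f$
whose only singularity is one ordinary double point. By irreducibility, the
vanishing cycles of these double points are conjugate up to sign under
$\pi_1(U)$.

For general $f$ the pencil $f-c$, $c\in\C$, lies in $U_1$ and meets
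$U_1\setminus U$ only at such general points. It is topologically locally trivial
near the toric boundary. Hence, up to homotopy, $\T$ is obtained from $W$ by
attaching $5$-cells along vanishing cycles. So the kernel of
$H_4(W)\to H_4(\T)$ is generated by vanishing cycles.

Let $h\in H^4(X,\C)$ be orthogonal to all vanishing cycles. Then $h|_W$ comes
from $H^4(\T,\C)$. The images of $H^4(X)$ and $H^4(\T)$ in $H^4(W)$ are pure Hodge
substructures of weights $4$ and $8$. Therefore $h|_W=0$.

Suppose now that some $h\in\mathcal H$ pairs non-trivially with a vanishing
cycle. By the Picard--Lefschetz formula this cycle lies in $\mathcal H$. Then all
vanishing cycles lie in $\mathcal H$, so they are orthogonal to $H^{4,0}(X)$. By
the previous paragraph $H^{4,0}(X)$ restricts to zero on $W$. This is impossible,
because $h^{4,0}(X)=1$ and the kernel of $H^4(X)\to H^4(W)$ has no component of
type $(4,0)$. Hence $\mathcal H$ is orthogonal to all vanishing cycles, and it
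restricts to zero on $W$.
\end{proof}

\begin{theorem}\label{main}
Let $\Delta$ be a $5$-dimensional reflexive polytope. Let $X$ be any smooth
projective model of a very general hypersurface with Newton polytope $\Delta$.
Then $Z^4(X)$ has a subgroup which maps onto $\Hom(\pist(X^*),\Q/\Z)$, and
\[ Z^4(X)=0\quad\Longleftrightarrow\quad\pist(X^*)=0 . \]
\end{theorem}

\begin{proof}
By birational invariance we may take $X=X_f\subset\PP$. By Corollary \ref{hodge},
$I(X)$ consists of Hodge classes. By Theorem \ref{rho}, its image in $Z^4(X)$
maps onto $G\cong\Hom(\pist(X^*),\Q/\Z)$.

It remains to show that every Hodge class $h\in H^4(X,\Z)$ is algebraic if
$M'=M$. Consider the exact sequence with integral coefficients
\[ \Lambda^3M=H^3(W)\stackrel{\partial}{\longrightarrow}H^4_D(X)\to
H^4(X)\to H^4(W). \]
By Theorem \ref{nl}, $h$ lifts to a class $\tilde h\in H^4_D(X)$. Removing the
singular locus of $D$ and using the Thom isomorphism, we get maps
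$r_v:H^4_D(X)\to H^2(Y_v)$. The composition $r_v\circ\partial$ is the residue.

Since $h|_W=0$, the rational class of $h$ lies in the image of the Gysin map from
$\bigoplus_vH^2(X_v,\Q)$ \cite[Corollaire 8.2.8]{De}. Polarized Hodge structures
are semisimple, so it is the image of a Hodge class. By the Lefschetz theorem on
$(1,1)$-classes, there are an integer $k>0$ and a $2$-dimensional algebraic cycle
$Z$ on $D$ with $kh=[Z]$ in $H^4(X,\Z)$. Therefore
\[ k\tilde h-[Z]=\partial\alpha\quad\mbox{in }H^4_D(X) \]
for some $\alpha\in\Lambda^3M$.

Applying $r_v$, we see that the residue of $\alpha$ is divisible by $k$ on
$Y_v\setminus|Z|$. So the image of $\alpha$ in $\Lambda^3M\otimes\Z/k\Z$ is
unramified. By Theorem \ref{unram} it is zero, that is, $\alpha=k\alpha'$. After
replacing $\tilde h$ by $\tilde h-\partial\alpha'$ we have $k\tilde h=[Z]$.

Now $r_v(\tilde h)$ is a torsion class on $Y_v\setminus|Z|$. A torsion class in
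$H^2$ of a smooth variety is the first Chern class of a flat line bundle of
finite order. Such a bundle is algebraic, so the class vanishes on a dense
Zariski open subset. Thus there is a closed subset $Z'\subset D$ of dimension
$2$, containing the singular locus of $D$, such that $\tilde h$ maps to zero in
\[ H^4_{D\setminus Z'}(X\setminus Z')=H^2(D\setminus Z'). \]
So $\tilde h$ comes from $H^4_{Z'}(X)=H_4(Z')$. This group is generated by the
fundamental classes of the surfaces in $Z'$. Hence $h$ is algebraic.
\end{proof}

\section{Examples of Calabi-Yau manifolds with non-algebraic classes}

Let $r\geq2$ and $d=2r+1$. We take
\[ M=\Z^d+\Z\cdot\tfrac12(e_1+\cdots+e_{2r}),\qquad
\Delta={\rm conv}(\pm e_1,\ldots,\pm e_d). \]
Then $N=D_{2r}\oplus\Z$, where $D_{2r}\subset\Z^{2r}$ is the lattice of vectors
with even sum of coordinates. The vertices of $\Delta^*=[-1,1]^d$ lie in $N$, so
$\Delta$ is reflexive. Every point of $M\setminus\Z^d$ has $\ell^1$-norm at least
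$r$. Hence
\begin{equation}\label{level}
M'=\Z^d,\qquad G\cong\Z/2\Z,\qquad(r-1)\Delta\cap M\subset M'.
\end{equation}
After rescaling the coordinates, $W$ is given by
\[ a_0+\sum_{i=1}^da_i(x_i+x_i^{-1})=0,\qquad y^2=x_1\cdots x_{2r}. \]
The generator $g\in G$ changes the sign of $y$. The spheres $S$ and $gS$ are the
two sheets over the locus where all $x_i$ are positive. For $r=2$ the mirror
$X^*$ is the quotient of a hypersurface of degree $(2,2,2,2,2)$ in $(\PP^1)^5$ by
an involution with $32$ isolated fixed points.

\begin{theorem}\label{ex}
For every $r\geq2$ and very general $a_i$, the variety $W$ has a smooth
projective simply connected Calabi-Yau compactification $X$ with holonomy
$SU(2r)$. The class $gs-s\in H^{2r}(X,\Z)$ is a non-algebraic Hodge class of
infinite order. It remains so on a very general deformation of $X$.
\end{theorem}

\begin{proof}
We first construct a coherent unimodular triangulation of $\Delta^*$. The heights
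$|u|^2$ on $[-1,1]^{2r}\cap D_{2r}$ define a subdivision of $[-1,1]^{2r}$ with
two kinds of cells.

A cell of the first kind is attached to an integral point $q$ of the cube with
odd sum of coordinates. It is the convex hull of those points $q\pm e_i$ which
lie in the cube. Any simplex of full dimension spanned by them uses every index
$i$, and exactly one index twice. So it has normalized volume $2$ in $\Z^{2r}$
and is unimodular in $D_{2r}$.

A cell of the second kind is the convex hull of the even vertices of one of the
$2^{2r}$ unit cubes. It has a coherent unimodular triangulation. For $r=2$ it is
a cross-polytope of normalized volume $8$ in $D_4$, and one takes the eight
simplices around a diagonal. In general its toric ideal has a quadratic Gr\"obner
basis \cite{CP}. The initial terms are squarefree, since all the points are
vertices, and \cite[Corollary 8.9]{St} gives the triangulation.

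Let $\omega$ be heights defining this triangulation for the cube $[0,1]^{2r}$.
Perturb $|u|^2$ first by a small multiple of $\omega(|u_1|,\ldots,|u_{2r}|)$, and
then generically. We get a coherent unimodular triangulation of $[-1,1]^{2r}$. It
cuts $\Delta^*$ into prisms of height $1$ over unimodular simplices. Any
refinement of this subdivision to a coherent lattice triangulation is unimodular.

The cones over the boundary simplices form a smooth projective fan $\Sigma$ with
$L=-K_\PP$. So $X\subset\PP$ has trivial canonical class, and $h^{i,0}(X)=0$ for
$0<i<2r$. The vectors $e_i\pm e_j$ $(i<j\leq2r)$ and $e_1+e_2+e_d$ generate $N$
and lie in faces of codimension $\geq2$ of $\Delta^*$. Hence $\pi_1(X)=0$ by
\cite[Corollary 1.9]{BK}. By the Beauville--Bogomolov decomposition, the holonomy
is $SU(2r)$.

By \eqref{level} and Theorem \ref{types}, the class $gs-s$ has type $(r,r)$. By
Theorem \ref{rho} it is not algebraic. The spheres $S$ and $gS$ are disjoint,
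totally real and of even dimension. So $(gs-s)^2=\pm4$, and the class has
infinite order.

Finally, $g$ acts trivially on $H^{2r,0}(X)$ and $H^{2r-1,1}(X)$, and hence on
$H^1(X,T_X)$. So it acts fibrewise on the universal deformation of $X$, which is
projective because $h^{2,0}(X)=0$. The characters of $G$ on the spaces $H^{p,q}$
are constant in this family. Hence $gs-s$ remains a Hodge class. The locus where
it is algebraic is a countable union of closed analytic subsets, none of which
contains the point corresponding to $X$.
\end{proof}

\begin{rem}
Odd primes also occur in Theorem \ref{main}. Let $\Delta$ be a simplex with
vertices $m_0,\ldots,m_5$, and let $M=\Z m+\sum_i\Z m_i$, as in the table.
\medskip
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||c|c|c||}
\hline\hline
$|\pist(X^*)|$ & relation among the vertices & $m$\\ \hline\hline
$3$ & $m_0+m_1+m_2+m_3+m_4+m_5=0$ & $\frac13(m_2+m_3+2m_4+2m_5)$\\ \hline
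$5$ & $m_0+m_1+m_2+m_3+m_4+5m_5=0$ & $\frac15(m_1+2m_2+3m_3+4m_4)$\\
\hline\hline
\end{tabular}
\end{center}
\medskip
In both cases the vertices of $\Delta^*$ take integral values on $M$, so $\Delta$
is reflexive. For a point of $M$ outside $\sum_i\Z m_i$, the fractional parts of
the barycentric coordinates add up to at least $2$. Such a point is not in
$\Delta$, so $M'=\sum_i\Z m_i$. Thus $Z^4(X)$ has a subquotient of order $3$,
respectively $5$.
\end{rem}

\begin{rem}\label{open}
It is natural to ask whether $Z^4(X)\cong\Hom(\pist(X^*),\Q/\Z)$ for every
$5$-dimensional reflexive polytope and very general $X$. We have proved this only
when the right hand side vanishes. In the other cases we have a lower bound. An
upper bound would require algebraic cycles representing multiples of the classes
$gs-s$. The rational Hodge conjecture predicts such cycles, but we have not
constructed them.
\end{rem}

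\begin{thebibliography}{AGIS}

\bibitem[AGIS]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan,
\emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to
periods}, Geom. Topol. 24 (2020).

\bibitem[B]{B} V. Batyrev, \emph{Dual polyhedra and mirror symmetry for
Calabi-Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem[BK]{BK} V. Batyrev, M. Kreuzer, \emph{Integral cohomology and mirror
symmetry for Calabi-Yau 3-folds}, arXiv:math/0505432.

\bibitem[BO]{BO} O. Benoist, J. C. Ottem, \emph{Failure of the integral Hodge
conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. 95
(2020).

\bibitem[BiG]{BiG} R. Bieri, J. R. J. Groves, \emph{The geometry of the set of
characters induced by valuations}, J. Reine Angew. Math. 347 (1984).

\bibitem[BrG]{BrG} U. Bruzzo, A. Grassi, \emph{On the Hodge conjecture for
hypersurfaces in toric varieties}, arXiv:1708.04944.

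\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, \emph{On the locus of Hodge
classes}, J. Amer. Math. Soc. 8 (1995).

\bibitem[CP]{CP} J. Chifman, S. Petrovi\'c, \emph{Toric ideals of phylogenetic
invariants for the general group-based model on claw trees $K_{1,n}$}, in:
Algebraic Biology, Lecture Notes in Comput. Sci. 4545, Springer, 2007.

\bibitem[CTV]{CTV} J.-L. Colliot-Th\'el\`ene, C. Voisin, \emph{Cohomologie non
ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. 161 (2012).

\bibitem[CLS]{CLS} D. Cox, J. Little, H. Schenck, \emph{Toric varieties}, Amer.
Math. Soc., 2011.

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44
(1974).

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids
and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants,
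resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Gr]{Gr} M. Gross, \emph{Special Lagrangian fibrations I: Topology}, in:
Integrable systems and algebraic geometry, World Scientific, 1998.

\bibitem[HN]{HN} C. Haase, B. Nill, \emph{Lattices generated by skeletons of
reflexive polytopes}, J. Combin. Theory Ser. A 115 (2008), arXiv:math/0507500.

\bibitem[HZ]{HZ} C. Haase, I. Zharkov, \emph{Integral affine structures on
spheres and torus fibrations of Calabi-Yau toric hypersurfaces I}, preprint,
2002.

\bibitem[Oka]{Oka} M. Oka, \emph{On the topology of the Newton boundary II}, J.
Math. Soc. Japan 32 (1980).

\bibitem[RS]{RS} H. Ruddat, B. Siebert, \emph{Period integrals from wall
structures via tropical cycles, canonical coordinates in mirror symmetry and
analyticity of toric degenerations}, Publ. Math. IH\'ES 132 (2020).

\bibitem[Sk]{Sk} B. Skauli, \emph{Curve classes on Calabi-Yau complete
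intersections in toric varieties}, arXiv:1911.03146.

\bibitem[SV]{SV} C. Soul\'e, C. Voisin, \emph{Torsion cohomology classes and
algebraic cycles on complex projective manifolds}, Adv. Math. 198 (2005).

\bibitem[St]{St} B. Sturmfels, \emph{Gr\"obner bases and convex polytopes}, Amer.
Math. Soc., 1996.

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et
th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[V1]{V1} C. Voisin, \emph{On integral Hodge classes on uniruled or
Calabi-Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).

\bibitem[V2]{V2} C. Voisin, \emph{Hodge theory and complex algebraic geometry
II}, Cambridge Univ. Press, 2003.

\bibitem[Zh]{Zh} I. Zharkov, \emph{Tropical abelian varieties, Weil classes and
the Hodge conjecture}, preprint, 2020.

\end{thebibliography}

\end{document}
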